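\documentclass[12pt]{amsart}

\usepackage{times,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\PI}{\partial_\infty}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ee}{\mathbf e}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\p}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[Asymptotic Plateau Problem in Higher Rank]{Asymptotic Plateau Problem in Higher Rank Symmetric Spaces: Centered Sets}
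\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the asymptotic Plateau problem for hypersurfaces in symmetric spaces of noncompact type of every rank. The separating sets at infinity which bound a minimal hypersurface are the same as those which bound an area minimizing one, and they are characterized by a star-shapedness condition in the Weyl chambers.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of noncompact type, with sphere at infinity $\PI X$. The asymptotic Plateau problem asks which sets $\Gamma\subset\PI X$ are limit sets of complete minimal submanifolds of $X$. In rank one, every closed hypersurface of $\PI X$ is such a limit set \cite{An,BL,La}; see \cite{CHR,Wo} for other negatively curved settings. Gromov raised the question of the asymptotic behavior of minimal varieties in general symmetric spaces \cite[Section 8.3]{Gr}. Kloeckner and Mazzeo posed the asymptotic Plateau problem in higher rank, naming $\BH^2\times\BH^2$ and $SL(3,\BR)/SO(3)$ as the first open cases \cite[Section 6]{KM}.

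Kleiner and Lang \cite{KL} solved the problem for cycles in the Tits boundary, with fillings whose dimension equals the rank. In higher rank such fillings are never hypersurfaces. Fr\k{a}czyk and Lowe \cite{FL} proved monotonicity estimates for minimal submanifolds of small codimension, but they do not prescribe a boundary at infinity. The results on limit sets of hypersurfaces that we know concern the products $\BH^n\times\BR$, e.g. \cite{ST,NST,KM,NT,Co}, and they show that obstructions appear. In particular, a curve in the sphere at infinity of $\BH^2\times\BR$ which bounds a minimal surface has to follow the Weyl chambers and the equator \cite{KM}.

Here we give a complete answer in codimension one. Each Weyl chamber of $\PI X$ has a distinguished interior point, its {\em center}, which is the direction of the half sum of the positive roots. We call a closed set $\Gamma\subset\PI X$ {\em centered} if, whenever it contains an interior point of a chamber, it contains the arc from that point to the center of the chamber. We call $\Gamma$ {\em separating} if it is nonempty and its complement is the disjoint union of two open sets, each with boundary $\Gamma$. For example, every closed embedded topological hypersurface is separating.

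\begin{thm}\label{main}
Let $X$ be a symmetric space of noncompact type of rank at least two, and let $\Gamma\subset\PI X$ be a separating set. The following are equivalent.
\begin{enumerate}
\item There is a minimal hypersurface $\Sigma$ in $X$ with $\PI\Sigma=\Gamma$.
\item There is an area minimizing hypersurface $\Sigma$ in $X$ with $\PI\Sigma=\Gamma$.
\item $\Gamma$ is centered.
\end{enumerate}
\end{thm}

No regularity is assumed for $\Gamma$. As usual, $\Sigma$ may have a singular set of codimension seven, and it is smooth and properly embedded when $\dim X\le 7$.

Our starting point is Coskunuzer's solution for tall curves in $\BH^2\times\BR$ \cite{Co}. He attaches a barrier to each point of the complement of the curve to hold the compact Plateau solutions in place, and he uses the fact that an area minimizing surface cannot enclose a thin region. We use both ideas, with paraboloids in place of his tall rectangles. The new difficulty is that the paraboloids attached to the two sides of $\Gamma$ overlap. We use the absence of thin regions to steer inside the paraboloids, and a hat guessing strategy of Butler, Hajiaghayi, Kleinberg and Leighton \cite{BHKL} to steer the two sides apart.

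Section \ref{secprem} fixes the notation and quotes the standard results that we need. Section \ref{seccent} introduces paraboloids and centered sets. Section \ref{secshadow} contains the steering construction, and Section \ref{secAPP} the proof of Theorem \ref{main}. Examples and remaining questions are in Section \ref{secremarks}. The proofs of two local lemmas are left to the appendix.

\section{Preliminaries}\label{secprem}

\subsection{Symmetric Spaces}

We refer to \cite{Eb,He} for this material. Throughout, $X=G/K$ has dimension $n$, rank $r\ge2$, and no Euclidean factor. Here $G$ is the identity component of the isometry group, and $K$ is the stabilizer of a point $o$. We write $|x|=d(o,x)$, and give $\overline X=X\cup\PI X$ the cone topology. For $S\subset X$, $\PI S$ is the set of its accumulation points in $\PI X$. For $W\subset \PI X$, $\C(W)$ is the union of the rays from $o$ to $W$. The letter $C$ stands for constants depending only on $X$.

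Let $\fa\cong\fa^*$ be a Cartan subspace, $\fa^+$ a closed Weyl chamber, and $\Pi$ the set of simple roots. Put $a_H=\exp H$. We scale the metric so that all roots have norm at most $1$. With $m_\alpha$ the multiplicities, let
$$2\rho=\sum_{\alpha>0}m_\alpha\alpha,\qquad h=|2\rho|,\qquad \ee=\rho/|\rho|.$$
Then $\alpha(\ee)>0$ for all $\alpha>0$. We decompose $H\in\fa$ as $H=s(H)\ee+z(H)$ with $z(H)\perp\ee$. On $\fa^+$ we have $|H|\le Cs(H)$.

\medskip\noindent{\em Polar coordinates.} Let $P$ be the minimal parabolic subgroup of $\fa^+$, and $\F=G/P$ the manifold of flags, i.e. of chambers at infinity. For $\xi=kP$ with $k\in K$, and $H\in\fa^+$, put $[\xi,H]=ka_Ho$. If $H\neq0$, let $[\xi,H]_\infty$ be the endpoint of the ray from $o$ through $[\xi,H]$. These points are {\em regular} if $H$ is interior to $\fa^+$. The center of the chamber $\xi$ is $\ee_\xi=[\xi,\ee]_\infty$.

Every $x\in X$ has the form $[\xi,H(x)]$. The map $H:X\to\fa^+$ is well defined and $1$-Lipschitz, and we write $z(x)=z(H(x))$. For regular $x$, the flag $\xi=\xi(x)$ is unique. The metric is $|dH|^2+\sum_{\alpha>0}\sinh^2\alpha(H)\,g_\alpha$, where $\sum g_\alpha$ is a $K$-invariant metric on $\F$. Hence
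\begin{gather}
d([\xi,H],[\xi',H])\le e^{|H|}d_\F(\xi,\xi'),\label{polar1}\\
|d\xi|\le3\sum_{\alpha\in\Pi}e^{-\alpha(H)}\quad\text{where }\min_{\alpha\in\Pi}\alpha(H)\ge1.\label{polar2}
\end{gather}
We also have
\begin{equation}\label{asym}
d(ga_Ho,[gP,H])\le d(o,go)\qquad (g\in G,\ H\in\fa^+).
\end{equation}
Indeed, $ga_{tH}o$ and $[gP,tH]$ are asymptotic rays, so their distance is nonincreasing in $t$.

\medskip\noindent{\em Horospherical coordinates.} Let $N$ be the subgroup with Lie algebra $\bigoplus_{\alpha>0}\fg_{-\alpha}$. Conjugation by $a_H$ multiplies $\fg_{-\alpha}$ by $e^{-\alpha(H)}$. In the global coordinates $(u,V)\mapsto ua_Vo$ on $N\times\fa$, the metric of $X$ is
\begin{equation}\label{horo}
|dV|^2+\sum_{\alpha>0}e^{2\alpha(V)}|\omega_\alpha|^2,
\end{equation}
where $\omega_\alpha$ is the $\fg_{-\alpha}$-component of $u^{-1}du$.

For each $\alpha\in\Pi$, fix a linear form of norm one on $\fg_{-\alpha}$, and extend it by zero on the other root spaces. As $\alpha$ is simple, it is the differential of a homomorphism $\chi_\alpha:N\to\BR$. For $k\in K$ and $x=kua_Vo$, define
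$$H_k(x)=V,\qquad \chi_{k,\alpha}(x)=\chi_\alpha(u),\qquad y_{k,\alpha}(x)=e^{-\alpha(V)}.$$
By (\ref{horo}), $H_k$ is $1$-Lipschitz and $|\nabla\chi_{k,\alpha}|=y_{k,\alpha}$.

The map $u\mapsto kuP$ is an open embedding of $N$ in $\F$. Let $\F_k$ be the image of $\{u: d(o,uo)<1\}$, and define continuous functions on $\F_k$ by $\chi_{k,\alpha}(kuP)=\chi_\alpha(u)$. Fix a finite set $K_0\subset K$ and $\epsilon>0$ such that every ball of radius $2\epsilon$ in $\F$ lies in some $\F_k$ with $k\in K_0$. We say that $\xi$ is {\em deep in} $\F_k$ if its $\epsilon$-ball lies in $\F_k$. If $x$ is regular and $\xi(x)=kuP\in\F_k$, then (\ref{asym}) gives
\begin{equation}\label{chart}
d(x,kua_{H(x)}o)\le1,\qquad\text{and so}\qquad |H_k(x)-H(x)|\le1.
\end{equation}

\subsection{Minimal and Area Minimizing Hypersurfaces}

\begin{defn}
A {\em minimal hypersurface} is the support of a stationary integral $(n-1)$-varifold. This includes all properly immersed smooth minimal hypersurfaces. A {\em minimizing region} in an open set $O\subset X$ is a set $Z\subset O$ whose perimeter cannot be decreased by a compactly supported change in $O$. We normalize $Z$ to be the support in $O$ of its own volume measure, and let $Z^*$ be the closure in $O$ of $O-Z$. An {\em area minimizing hypersurface} in $X$ is the boundary of a minimizing region in $X$.
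\end{defn}

\begin{lem}\label{gmt} \cite{Fe,Si,Ma} [Regularity, Density and Compactness] Let $Z$ be a minimizing region in $O$.
\begin{enumerate}
\item $Z^*$ is a minimizing region, and $\partial Z=\partial Z^*=Z\cap Z^*$ is a minimal hypersurface in $O$. It is smooth and embedded outside a closed set of dimension at most $n-8$.
\item There is $\theta=\theta(X)>0$ such that $\vol(Z\cap B(x,t))\ge\theta t^n$ whenever $x\in Z$, $t\le1$ and $B(x,t)\subset O$.
\item If $Z_i$ are minimizing regions in open sets which exhaust $X$, then a subsequence converges in $L^1_{loc}$ to a minimizing region $Z_\infty$ in $X$. By {\rm(2)}, a point which lies in $Z_i$ for all large $i$ lies in $Z_\infty$. The same holds for $Z_i^*$ and $Z_\infty^*$.
\end{enumerate}
\end{lem}

For a smooth function $f$ with $\nabla f\ne0$, put
$$\M f=\Delta f-\Hess f(\mathbf n,\mathbf n),\qquad \mathbf n=\nabla f/|\nabla f|.$$
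This is $|\nabla f|$ times the mean curvature of the level sets of $f$.

\begin{lem}\label{maxp} \cite[Theorem 1]{Wh} [Maximum Principle] Let $Y$ be a minimal hypersurface or a minimizing region in an open set. If $f|_Y$ has a local maximum at $p$ and $\nabla f(p)\neq0$, then $\M f(p)\le0$.
\end{lem}

The case of a region follows from that of a hypersurface, since $p$ must lie in $\partial Y$.

\section{Centered Sets in $\PI X$}\label{seccent}

\subsection{Paraboloids}

Let $\kappa=h/4r$, and consider the solid paraboloid
$$\p=\{V\in\fa : s(V)\ge\kappa|z(V)|^2\}.$$
On $\p$ we have $|z(V)|\le(|V|/\kappa)^{1/2}$. Hence there are $c,D_0>0$ such that
\begin{equation}\label{parab}
\alpha(V)\ge c|V|\qquad\text{for all }\alpha>0\text{ and all }V\in\p\text{ with }|V|\ge D_0.
\end{equation}

The first lemma says that a minimal hypersurface which enters a paraboloid must run along its whole length. The barrier behind it is a thickened version of the bowl soliton of mean curvature flow \cite{AW}.

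\begin{lem}\label{barrier} [Paraboloids] There are a bounded neighborhood $U$ of the identity in $N$, with $a_HUa_{-H}\subset U$ for all $H\in\fa^+$, and a closed set $\R$ with
$$o\in\R\subset\{ua_Vo : u\in U,\ V\in\p\},$$
which have the following property. Let $g\in G$, and let $Y$ be a minimal hypersurface or a minimizing region in an open set containing $g\R$. If $go\in Y$, then for every $\gamma\in\Pi$ and $t>0$, the set $Y\cap g\R$ contains a point $gua_Vo$ with $u\in U$, $V\in\p$ and $\gamma(V)=t$.
\end{lem}

The second lemma says that a minimizing region is never thin: it cannot stay close to a level set of $\chi_{k,\alpha}$. It is false for hypersurfaces, since these level sets are themselves minimal.

\begin{lem}\label{side} [No Thin Regions] For every $A>0$ there is $L=L(A,X)\ge3$ with the following property. Let $Z$ be a minimizing region in $X$, and let $q\in Z$, $k\in K$, $\alpha\in\Pi$, $\tau\in\BR$. Then there is $p\in Z$ with
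$$d(p,q)\le L\qquad\text{and}\qquad|\chi_{k,\alpha}(p)-\tau|\ge A\,y_{k,\alpha}(p).$$
\end{lem}

Both lemmas are proved in the appendix. Our first application prescribes a minimizing region near the centers. The argument is that of \cite[Theorem 4.1, Step 1]{Co}, which goes back to \cite{An}.

\begin{lem}\label{pin} [Prescribing the Centers] Let $\Lambda^+,\Lambda^-\subset\F$ be disjoint nonempty compact sets. There is a minimizing region $E$ in $X$ such that $\ee_\xi\notin\PI E^*$ for all $\xi\in\Lambda^+$, and $\ee_\xi\notin\PI E$ for all $\xi\in\Lambda^-$.
\end{lem}

\begin{proof}
Identify $\PI X$ with the unit sphere of $T_oX$. Choose a smooth compact domain $W\subset\PI X$ which contains the centers of $\Lambda^+$ in its interior and misses the centers of $\Lambda^-$.

Suppose that $k_ia_{H_i}o\to\ee_\xi$, with $k_i\in K$ and $H_i\in\fa^+$, and let $u_i\in U$, $V_i\in\p$ be arbitrary. Then $u_i'=a_{H_i}u_ia_{-H_i}$ tends to the identity, and the direction of $H_i+V_i$ tends to $\ee$. Therefore
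$$k_ia_{H_i}u_ia_{V_i}o=k_iu_i'a_{H_i+V_i}o\longrightarrow\ee_\xi.$$
It follows that the centers of $\Lambda^+$ have an open neighborhood $O^+$ in $\overline X$ such that, for each $ka_Ho\in O^+$ with $k\in K$ and $H\in\fa^+$, the set $ka_H\R$ lies in the interior of $\C(W)$. Likewise, the centers of $\Lambda^-$ have a neighborhood $O^-$ for which these sets lie in $X-\C(W)$.

Let $S_R$ be a least area chain mod $2$ with the same boundary as $\C(\partial W)\cap B(o,R)$. It exists by \cite{Fe}, and it minimizes area in all of $X$, because the nearest point projection onto the closed ball is $1$-Lipschitz. The two chains together bound a bounded set $Y_R$. Let $E_R=\C(W)\triangle Y_R$. The boundary of $E_R$ is the sum of $S_R$ and $\C(\partial W)-B(o,R)$, so $E_R$ is a minimizing region off the closure of the latter set.

The part of $E_R^*$ in the interior of $\C(W)$ is bounded. By Lemma \ref{barrier}, $E_R^*$ therefore misses $O^+$. In the same way $E_R$ misses $O^-$. Let $E$ be a limit of the $E_R$ as $R\to\infty$. Then $E$ contains the open set $O^+\cap X$, so $E^*$ misses it. Similarly $E$ misses $O^-$.
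\end{proof}

\subsection{Centered Sets}

\begin{defn}\label{centdef} [Centered Sets] A closed set $\Gamma\subset\PI X$ is {\em centered} if $[\xi,H+t\ee]_\infty\in\Gamma$ for all $t\geq0$, whenever $[\xi,H]_\infty$ is a regular point of $\Gamma$.
\end{defn}

By (\ref{asym}), $g[\xi,H]_\infty=[g\xi,H]_\infty$, so this does not depend on $o$.

\begin{lem}\label{arcs}
Let $\Gamma$ be centered, and let $\PI X-\Gamma$ be the disjoint union of open sets $\Omega^+$ and $\Omega^-$. For $\xi\in\F$, $H\in\fa^+-\{0\}$ and $t\ge0$, the points $[\xi,H]_\infty$ and $[\xi,H+t\ee]_\infty$ cannot lie one in $\Omega^+$ and the other in $\Omega^-$.
\end{lem}

\begin{proof}
If they do, this persists when $H$ is perturbed into the interior of $\fa^+$. Then $[\xi,H+t'\ee]_\infty$ is a regular point of $\Gamma$ for some $t'\in(0,t)$. As $\Gamma$ is centered, $[\xi,H+t\ee]_\infty\in\Gamma$, a contradiction.
\end{proof}

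\section{Shadows}\label{secshadow}

By Lemma \ref{barrier}, a minimizing region through $x=ka_Ho$ accumulates at a center in the limit set of $ka_H\R$. This is not enough to separate two points in the same chamber, since their paraboloids always meet. In this section we replace the limit set of the paraboloid by a much smaller set, the {\em shadow} of $x$.

\begin{prop}\label{shadow} [Shadows] One can assign to each $x\in X$ a nonempty compact set $\Lambda(x)\subset\F$ so that the following hold.
\begin{enumerate}
\item If $Z$ is a minimizing region in $X$ and $x\in Z$, then $\ee_\xi\in\PI Z$ for some $\xi\in\Lambda(x)$.
\item If $\xi\in\Lambda(x)$, then $d(x,[\xi,H(x)])\le C$.
\item If $\Lambda(x)\cap\Lambda(x')\neq\emptyset$, then $|z(x)-z(x')|\le C(1+|x|+|x'|)^{4/5}$.
\end{enumerate}
\end{prop}

The shadow will consist of the limits of certain chains of points. A chain alternates long steps, given by Lemma \ref{barrier}, with side steps, given by Lemma \ref{side}. Each side step keeps one coordinate of the limit away from one chosen value, much like a move in McMullen's absolute game \cite{Mc}.

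\subsection{Chains}

Fix $C_0\ge1$ with $d(o,uo)\le C_0/2$ on $U$. Define, in this order,
\begin{gather*}
C_1=2C_0e^{C_0}+1/c,\qquad A=24C_1,\qquad L=L(A,X),\\
C_2=(C_0+L+3C_1)e^{C_0+L},\qquad Q=3rC_2e^{C_0+1}.
\end{gather*}
Then choose $D_1\ge D_0$ so large that
\begin{equation}\label{D1}
e^{C_0+L-cD_1}\le 1/L,\qquad cD_1\ge2C_0+L+1,\qquad Qe^{-cD_1}<\epsilon.
\end{equation}

\begin{defn} [Chains] A {\em task} is a triple $(k,\gamma,t)\in K_0\times\Pi\times\BR$. Let $(k_i,\gamma_i,t_i)$, $i\ge1$, be a finite or infinite list of tasks. A {\em chain} from $x$ performing these tasks consists of points $x=p_0,q_1,p_1,q_2,p_2,\dots$, flags $\eta_i$, vectors $V_i\in\p$, and real numbers $\tau_i$, called {\em targets}, subject to two conditions. Put $p_i'=[\eta_i,H(p_{i-1})]$ and $q_i'=[\eta_i,H(p_{i-1})+V_i]$.
\begin{itemize}
\item (Long step) $\gamma_i(V_i)=t_i-\gamma_i(H(p_{i-1}))\ge D_1$, and both $d(p_{i-1},p_i')$ and $d(q_i,q_i')$ are at most $C_0$.
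\item (Side step) $d(p_i,q_i)\le L$ and $|\chi_{k_i,\gamma_i}(p_i)-\tau_i|\ge A\,y_{k_i,\gamma_i}(p_i)$.
\end{itemize}
\end{defn}

Note that $|V_i|\ge D_1$, so (\ref{parab}) applies and $V_i\in\fa^+$. Note also that
\begin{equation}\label{level}
|\gamma_i(H(q_i))-t_i|\le C_0,\qquad|\gamma_i(H(p_i))-t_i|\le C_0+L.
\end{equation}

\begin{lem}\label{extend}
Let $Z$ be a minimizing region in $X$ containing the last point $p_{i-1}$ of a finite chain. Let $(k_i,\gamma_i,t_i)$ be a task with $t_i\ge\gamma_i(H(p_{i-1}))+D_1$. Then there is a long step to a point $q_i\in Z$. For any subsequent choice of $\tau_i$, there is a side step to a point $p_i\in Z$.
\end{lem}

\begin{proof}
Write $p_{i-1}=ka_Ho$ with $k\in K$, $H\in\fa^+$. Lemma \ref{barrier} gives $q_i=ka_Hua_{V_i}o\in Z$ with $\gamma_i(H+V_i)=t_i$. Let $u'=a_Hua_{-H}\in U$ and $\eta_i=ku'P$. By (\ref{asym}), $q_i=ku'a_{H+V_i}o$ is within $C_0/2$ of $q_i'$. Likewise $ku'a_Ho=ka_Huo$ is within $C_0/2$ of $p_i'$, and it is within $C_0/2$ of $p_{i-1}$. The side step is Lemma \ref{side}.
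\end{proof}

\begin{lem}\label{limit} [Limit Flag] For an infinite chain, the flags $\xi(p_i)$ converge to a flag $\xi$ with $d_\F(\xi,\eta_1)\le Qe^{-c|V_1|}$. Suppose that $\xi$ is deep in $\F_k$. Then for all $i\ge1$ and $\alpha\in\Pi$,
\begin{equation}\label{read}
|\chi_{k,\alpha}(\xi)-\chi_{k,\alpha}(q_i)|\le Qe^{-\alpha(H(q_i))}.
\end{equation}
If moreover $k_i=k$, then with $\chi=\chi_{k,\gamma_i}$,
\begin{equation}\label{miss}
|\chi(\xi)-\chi(q_i)|\le Qe^{-t_i}\qquad\text{and}\qquad|\chi(\xi)-\tau_i|\ge Q^{-1}e^{-t_i}.
\end{equation}
\end{lem}

\begin{proof}
Join the points $p_0,p_1',q_1',q_1,p_1,p_2',\dots$ by geodesic segments. Fix $\alpha\in\Pi$ and let $w_i=e^{-\alpha(H(p_i))}$. We estimate the integral of $e^{-\alpha(H)}$ along this path.

By (\ref{parab}), the segment from $p_i'$ to $q_i'$ contributes at most $w_{i-1}/c$. Each of the two segments adjacent to it contributes at most $C_0e^{C_0}w_{i-1}$. On the segment from $q_i$ to $p_i$, (\ref{D1}) gives $e^{-\alpha(H)}\le w_{i-1}/L$. So this segment contributes at most $w_{i-1}$, and $w_i\le w_{i-1}/3$. Summing, we get
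\begin{equation}\label{tails}
\int_{p_i}^\infty e^{-\alpha(H)}\le3C_1e^{-\alpha(H(p_i))},\qquad\int_{q_i'}^\infty e^{-\alpha(H)}\le C_2e^{-\alpha(H(q_i))}.
\end{equation}

We have $\alpha(H(q_1))\ge c|V_1|-C_0$. On the path from $q_1'$ onwards, $\alpha(H)\ge\alpha(H(q_1))-C_0-L\ge1$. By (\ref{polar2}) and (\ref{tails}), the projection of this path to $\F$, which starts at $\eta_1$, has length at most $Qe^{-c|V_1|}<\epsilon$. This proves the first assertion.

If $\xi$ is deep in $\F_k$, the projection stays in $\F_k$. By (\ref{chart}), $y_{k,\alpha}$ and $e^{-\alpha(H)}$ then agree up to a factor $e$ along the path from $q_1'$ onwards. Also by (\ref{chart}),
$$|\chi_{k,\alpha}(p_i)-\chi_{k,\alpha}(\xi(p_i))|\le e\,w_i\to0,$$
so $\chi_{k,\alpha}(p_i)\to\chi_{k,\alpha}(\xi)$. Since $|\nabla\chi_{k,\alpha}|=y_{k,\alpha}$, the second estimate in (\ref{tails}) bounds the left side of (\ref{read}) by $eC_2e^{-\alpha(H(q_i))}$. With (\ref{level}), this gives (\ref{read}) and the first half of (\ref{miss}).

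Finally, let $k_i=k$ and $y=y_{k,\gamma_i}(p_i)$. The first estimate in (\ref{tails}) gives $|\chi(\xi)-\chi(p_i)|\le3e^2C_1y\le23C_1y$. As $A=24C_1$, we obtain $|\chi(\xi)-\tau_i|\ge y\ge e^{-1-C_0-L}e^{-t_i}\geq Q^{-1}e^{-t_i}$.
\end{proof}

Let $\mathcal A\subset\BR$ be a two-sided arithmetic progression with step at least $4Qe^{-t_i}$. We say that a chain {\em avoids $\mathcal A$} at its $i$th task if $\tau_i$ is a point of $\mathcal A$ nearest to $\chi_{k_i,\gamma_i}(q_i)$. The other points of $\mathcal A$ are then at distance at least $2Qe^{-t_i}$ from $\chi_{k_i,\gamma_i}(q_i)$. So if the limit flag $\xi$ is deep in $\F_{k_i}$, (\ref{miss}) gives
\begin{equation}\label{avoid}
\dist(\chi_{k_i,\gamma_i}(\xi),\mathcal A)\ge Q^{-1}e^{-t_i}.
\end{equation}

\subsection{Gates}

When a chain crosses the level $\alpha=t$, it can influence $\chi_{k,\alpha}(\xi)$ at the scale $e^{-t}$. After the crossing, it knows $\chi_{k,\alpha}(\xi)$ to that accuracy. Suppose that two chains cross a level of $\alpha$ and a level of $\beta$ in opposite orders. Then each of them, when it acts on one coordinate, already knows the other. This is the situation of the hat guessing game on a complete bipartite graph, and we adapt the winning strategy of \cite{BHKL} to force the limits apart.

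Let
$$D=D_1+C_0+L,\qquad m=\lceil8Q^2\rceil,\qquad M=\lceil12Q^2e^{mD}\rceil,\qquad I=m^M.$$
Let $f_1,\dots,f_I$ be all the maps $\BZ/M\BZ\to\BZ/m\BZ$. We regard residue classes as subsets of $\BZ$, so their real multiples are arithmetic progressions.

A {\em gate} is a tuple $(k,\alpha,\beta,t_\alpha,t_\beta)$, where $k\in K_0$, $\alpha\ne\beta$ are simple roots, and $t_\alpha,t_\beta\in\BR$. Given a gate, put
$$\delta=\frac{e^{-t_\alpha-mD}}{3Q},\qquad\ell_i=\frac{e^{-t_\beta-iD}}{2Q}\quad(1\le i\le I),$$
and for $\zeta\in\BR$ define
$$\mathcal L(\zeta)=\{\iota\in\BZ/M\BZ:\ \dist(\zeta,\ell_if_i(\iota))\ge\ell_i\text{ for all }i\}.$$
This set has fewer than $m$ elements. Otherwise some $f_i$ would map it onto $\BZ/m\BZ$, and we would get $\dist(\zeta,\ell_i\BZ)\ge\ell_i$, which is impossible.

\begin{defn} [Passing a Gate] A chain can pass the gate in two ways.
\begin{itemize}
\item As a {\em sender}, it performs the consecutive tasks $(k,\beta,t_\beta+iD)$ for $1\le i\le I$. Let $q$ be the end of the first of these long steps, and let $\iota$ be the class of $\lfloor\chi_{k,\alpha}(q)/\delta\rfloor$ modulo $M$. At the $i$th of these tasks, the chain avoids $\ell_if_i(\iota)$.
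\item As a {\em receiver}, it performs the consecutive tasks $(k,\alpha,t_\alpha+iD)$ for $1\le i\le m$. Let $q'$ be the end of the first of these long steps, and let $\iota_1,\dots,\iota_m$ be classes modulo $M$ which include all elements of $\mathcal L(\chi_{k,\beta}(q'))$. At the $i$th of these tasks, the chain avoids $\delta\iota_i$.
\end{itemize}
\end{defn}

These progressions have steps $m\ell_i\ge4Qe^{-t_\beta-iD}$ and $M\delta\ge4Qe^{-t_\alpha}$, as required for (\ref{avoid}).

\begin{lem}\label{gate} [Gates Separate] Let $D_2=ID+\log(4Q^2)$. Suppose that one infinite chain passes the gate as a sender with $\alpha(H(q))\ge t_\alpha+D_2$, and that another passes it as a receiver with $\beta(H(q'))\ge t_\beta+D_2$. If their limit flags $\xi,\xi'$ are deep in $\F_k$, then
$$|\chi_{k,\beta}(\xi)-\chi_{k,\beta}(\xi')|\ge\ell_I/2\qquad\text{or}\qquad|\chi_{k,\alpha}(\xi)-\chi_{k,\alpha}(\xi')|\ge\delta.$$
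\end{lem}

\begin{proof}
Assume that the first inequality fails, and let $\zeta=\chi_{k,\beta}(q')$. By (\ref{read}), $|\zeta-\chi_{k,\beta}(\xi')|\le\ell_I/2$. Hence $|\zeta-\chi_{k,\beta}(\xi)|\le\ell_I\le\ell_i$ for all $i$. By (\ref{avoid}) for the sender, $\dist(\chi_{k,\beta}(\xi),\ell_if_i(\iota))\ge2\ell_i$ for all $i$. So $\iota\in\mathcal L(\zeta)$, and the receiver avoids $\delta\iota$ at one of its tasks. By (\ref{avoid}) again,
$$\dist(\chi_{k,\alpha}(\xi'),\delta\iota)\ge3\delta.$$
On the other hand, (\ref{read}) gives $|\chi_{k,\alpha}(\xi)-\chi_{k,\alpha}(q)|\le\delta$. By the definition of $\iota$, $\dist(\chi_{k,\alpha}(\xi),\delta\iota)\le2\delta$. The second inequality follows.
\end{proof}

\subsection{Placing the Gates}

We now fix one sequence of gates which serves all pairs of starting points. For $\gamma\in\Pi$ let $\hat\gamma=\gamma/\gamma(\ee)$, and fix an integer $b$ with $b\ge1/\gamma(\ee)$ for all $\gamma\in\Pi$. The forms $\lambda_{\alpha\beta}=\hat\alpha-\hat\beta$ vanish on $\ee$ and have norm at most $2b$. Since $\Pi$ is a basis of $\fa^*$, their common kernel is exactly $\BR\ee$. As $\lambda_{\beta\alpha}=-\lambda_{\alpha\beta}$, we get
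\begin{equation}\label{basis}
|z|\le C\max_{\alpha\ne\beta}\lambda_{\alpha\beta}(z)\qquad\text{for }z\perp\ee.
\end{equation}

Let $J_0$ be a large integer, depending only on $X$. It is subject to finitely many lower bounds below, and the constants $C$ which enter these bounds do not depend on it. The {\em stages} are the numbers $J=J_0,2J_0,4J_0,\dots$. In stage $J$, enumerate the quadruples $(k,\alpha,\beta,\nu)$ with $k\in K_0$, $\alpha\ne\beta$ in $\Pi$, and $\nu$ an integer with $|\nu|\le2bJ$. There are at most $\Theta J$ of them, where $\Theta=5br^2|K_0|$. To the $l$th quadruple we assign the {\em time} $T=20bJ^5(\Theta J+l)$ and the gate $(k,\alpha,\beta,t_\alpha,t_\beta)$ with
$$t_\alpha=\alpha(\ee)(T+\nu J^4),\qquad t_\beta=\beta(\ee)T.$$
Thus $20b\Theta J^6\le T\le40b\Theta J^6$, and $T$ exceeds the time of every earlier gate by at least $20bJ^5$. If $J_0^5\ge ID$, every task $(k,\gamma,t)$ of this gate satisfies
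\begin{equation}\label{slot}
|t/\gamma(\ee)-T|\le3bJ^5.
\end{equation}

\begin{defn} [Admissible Chains and Shadows] For $x\in X$, let $J(x)$ be the first stage with $|x|\le J(x)^5$. An infinite chain from $x$ is {\em admissible} if its tasks consist of passing all the gates of the stages $J\ge J(x)$, in order of time. It passes the gate of $(k,\alpha,\beta,\nu)$ as a sender if $\lambda_{\alpha\beta}(z(x))\ge\nu J^4$, and as a receiver otherwise. The {\em shadow} $\Lambda(x)$ is the closure of the set of limit flags of all admissible chains from $x$.
\end{defn}

\begin{lem}\label{drift}
Consider a finite or infinite chain from $x$ which follows these rules. If its $i$th task belongs to stage $J$, then
\begin{equation}\label{zdrift}
|z(q_i)-z(x)|\le J^4/4b,\qquad|z(p_i)-z(x)|\le J^4/4b.
\end{equation}
Moreover, every minimizing region in $X$ which contains $x$ contains the points $p_i,q_i$ of an admissible chain from $x$.
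\end{lem}

\begin{proof}
There are at most $2\Theta J$ gates up to stage $J$, with at most $I$ tasks each. So $i\le CJ$. Both $H(q_i)$ and $H(p_i)$ differ from $H(x)+V_1+\dots+V_i$ by at most $i(C_0+L)\le CJ$. By (\ref{parab}), (\ref{level}) and (\ref{slot}),
$$c\sum_{l\le i}|V_l|\le\gamma_i\Big(\sum_{l\le i}V_l\Big)\le t_i+CJ\le CJ^6.$$
As $V_l\in\p$, the Cauchy--Schwarz inequality gives
$$\sum_{l\le i}|z(V_l)|\le\Big(\frac i\kappa\sum_{l\le i}|V_l|\Big)^{1/2}\le CJ^{7/2}.$$
This proves (\ref{zdrift}) for large $J_0$.

For the last assertion we use induction and Lemma \ref{extend}. We only need to check that the next task $(k,\gamma,t)$ satisfies $t\ge\gamma(H(p_i))+D_1$. If it belongs to the same gate as the $i$th task, this follows from (\ref{level}) and the choice of $D$.

Otherwise it is the first task of a gate, say with stage $J$ and time $T$. If $i\ge1$, let $T'\le T-20bJ^5$ be the time of the previous gate. By (\ref{zdrift}), $|z(p_i)|\le2J^5$. Using (\ref{level}) and (\ref{slot}), we get for large $J_0$
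\begin{align*}
\hat\gamma(H(p_i))&\le\hat\gamma_i(H(p_i))+2b|z(p_i)|\\
&\le T'+3bJ^5+b(C_0+L)+4bJ^5\le T-12bJ^5.
\end{align*}
The final bound also holds for $i=0$, since $\hat\gamma(H(x))\le bJ^5$. By (\ref{slot}), $t-\gamma(H(p_i))\ge9J^5\ge D_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shadow}]
Since $X$ itself is a minimizing region, $\Lambda(x)$ is nonempty by Lemma \ref{drift}.

(1) Take an admissible chain from $x$ in $Z$, with limit flag $\xi\in\Lambda(x)$. In stage $J$ we have $|z(p_i)|\le2J^5$, while $|H(p_i)|\ge t_i-C_0-L\ge J^6$. So the direction of $H(p_i)$ tends to $\ee$, and $p_i\to\ee_\xi$.

(2) Let $\xi$ be the limit flag of an admissible chain from $x$, and $J=J(x)$. Then $|V_1|\ge t_1-\gamma_1(H(x))\ge J^6$. By (\ref{polar1}) and Lemma \ref{limit},
$$d(x,[\xi,H(x)])\le C_0+e^{J^5}Qe^{-cJ^6}\le C_0+1$$
for large $J_0$. This inequality passes to the closure.

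(3) Let $\xi_*\in\Lambda(x)\cap\Lambda(x')$ and $J=\max\{J(x),J(x')\}$. Since $J_0$ depends only on $X$, $J^4\le C(1+|x|+|x'|)^{4/5}$. By (\ref{basis}), it is enough to show that $\lambda_{\alpha\beta}(z(x)-z(x'))<3J^4$ for all $\alpha\ne\beta$. Suppose that this fails for $\lambda=\lambda_{\alpha\beta}$. Then there is an integer $\nu$ with
$$\lambda(z(x'))\le(\nu-1)J^4,\qquad(\nu+1)J^4\le\lambda(z(x)),$$
and $|\nu|\le2bJ$ because $|x|,|x'|\le J^5$. Choose $k\in K_0$ such that $\F_k$ contains the $2\epsilon$-ball around $\xi_*$. Consider the gate of $(k,\alpha,\beta,\nu)$ in stage $J$, with time $T$.

Every admissible chain from $x$ passes this gate as a sender. By (\ref{level}), $\hat\beta(H(q))\ge T$. So by (\ref{zdrift}),
$$\hat\alpha(H(q))=\hat\beta(H(q))+\lambda(z(q))\ge T+\nu J^4+J^4/2.$$
Every admissible chain from $x'$ passes it as a receiver. Here $\hat\alpha(H(q'))\ge T+\nu J^4$, so
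$$\hat\beta(H(q'))=\hat\alpha(H(q'))-\lambda(z(q'))\ge T+J^4/2.$$
If $J_0^4\ge2bD_2$, these are the two inequalities required in Lemma \ref{gate}. But the limit flags of the two chains can be taken arbitrarily close to $\xi_*$, and then they are deep in $\F_k$. As $\delta$ and $\ell_I$ depend only on the gate, Lemma \ref{gate} contradicts the continuity of $\chi_{k,\alpha}$ and $\chi_{k,\beta}$ at $\xi_*$.
\end{proof}

\section{Asymptotic Plateau Problem in $X$}\label{secAPP}

An area minimizing hypersurface is minimal, so the following statement implies Theorem \ref{main}.

\begin{thm}\label{APP}
Let $\Gamma\subset\PI X$ be a centered separating set, with sides $\Omega^+$ and $\Omega^-$. There is a minimizing region $E$ in $X$ such that $\Sigma=\partial E$ satisfies
$$\PI\Sigma=\Gamma,\qquad\PI E=\Omega^+\cup\Gamma,\qquad\PI E^*=\Omega^-\cup\Gamma.$$
Furthermore, there is a constant $C_*$ depending only on $X$ such that
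$$d(x,\C(\Gamma))\le C_*(1+|x|)^{4/5}\qquad\text{for all }x\in\Sigma.$$
Conversely, the limit set of every minimal hypersurface in $X$ is centered.
\end{thm}

\noindent{\em Outline of the proof:} We take as barriers the parts $\X^\pm$ of the cones over $\Omega^\pm$ which are far from the cone over $\Gamma$. Because $\Gamma$ is centered, points of $\X^+$ and $\X^-$ have disjoint shadows. By prescribing a minimizing region on finitely many shadows, we force it to contain finitely many given points of $\X^+$ and to miss finitely many given points of $\X^-$. A limit of such regions is the solution. The converse comes from applying Lemma \ref{barrier} far out in a chamber.

\begin{proof}
\step{1} [Existence] Every centered separating set $\Gamma$ bounds a hypersurface $\Sigma$ as above.

\step{1A} The barriers $\X^\pm$.

\medskip
For a constant $C_*$ to be fixed in Step 1B, define the open sets
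$$\X^\pm=\{x\in\C(\Omega^\pm):\ d(x,\C(\Gamma))>C_*(1+|x|)^{4/5}\}.$$
If the ray from $o$ through $x$ makes an angle at least $\vartheta\le\pi/2$ with every ray to $\Gamma$, then $d(x,\C(\Gamma))\ge|x|\sin\vartheta$, as the curvature is nonpositive. Hence each point of $\Omega^\pm$ has a neighborhood $O$ in $\overline X$ with $O\cap X\subset\X^\pm$.

\step{1B} If $x\in\X^+$ and $x'\in\X^-$, then $\Lambda(x)\cap\Lambda(x')=\emptyset$.

\medskip
Suppose that $\xi$ lies in both shadows. By symmetry we may assume that $t=s(H(x))-s(H(x'))\ge0$. Then $|x'|\le Cs(H(x'))\le C|x|$. Put $H=H(x')$, so that $H(x)=H+t\ee+z(x)-z(x')$. By parts (2) and (3) of Proposition \ref{shadow},
$$d(x',[\xi,H])\le C,\qquad d(x,[\xi,H+t\ee])\le C(1+|x|)^{4/5}.$$
Fix $C_*$ larger than these two constants. Then the geodesic segments from $x'$ to $[\xi,H]$ and from $x$ to $[\xi,H+t\ee]$ miss $\C(\Gamma)$, and in particular miss $o$. So $[\xi,H]_\infty\in\Omega^-$ and $[\xi,H+t\ee]_\infty\in\Omega^+$. This contradicts Lemma \ref{arcs}.

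\step{1C} There is a minimizing region $E$ with $\X^+\subset E$ and $\X^-\subset E^*$.

\medskip
Choose dense sequences $\{x_i^\pm\}$ in $\X^\pm$. By Step 1B, the compact sets
$$\Lambda_j^\pm=\Lambda(x_1^\pm)\cup\dots\cup\Lambda(x_j^\pm)$$
are disjoint. Let $E_j$ be the minimizing region which Lemma \ref{pin} gives for this pair. For $i\le j$, the region $E_j^*$ does not accumulate at any center of $\Lambda(x_i^+)$. By Proposition \ref{shadow}(1), $x_i^+\notin E_j^*$, and so $x_i^+\in E_j$. In the same way $x_i^-\in E_j^*$.

By Lemma \ref{gmt}(3), a subsequence of $\{E_j\}$ converges to a minimizing region $E$ with $x_i^+\in E$ and $x_i^-\in E^*$ for all $i$. Since $E$ and $E^*$ are closed, the claim follows.

\step{1D} $\PI\Sigma=\Gamma$ for $\Sigma=\partial E$.

\medskip
As $\X^\pm$ are open, $E^*$ misses $\X^+$ and $E$ misses $\X^-$. So $\Sigma=E\cap E^*$ misses $\X^+\cup\X^-$, which is the stated distance bound. By Step 1A, $\PI E$ contains $\Omega^+$ and misses $\Omega^-$. It is closed, so it equals $\Omega^+\cup\Gamma$. Similarly $\PI E^*=\Omega^-\cup\Gamma$, and therefore $\PI\Sigma\subset\Gamma$.

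Now let $v\in\Gamma$, and let $O$ be a truncated cone neighborhood of $v$. The connected set $O\cap X$ meets both of the closed sets $E$ and $E^*$, which cover $X$. Hence it meets $\Sigma$, and $v\in\PI\Sigma$.

\step{2} [Nonexistence] If $\Sigma$ is a minimal hypersurface in $X$, then $\PI\Sigma$ is centered.

\medskip
Let $[\xi,H]_\infty\in\PI\Sigma$ be regular, with $|H|=1$, and let $t>0$. Choose points $k_ia_{H_i}o\in\Sigma$ converging to it, with $k_i\in K$ and $H_i\in\fa^+$. Then $H_i/|H_i|\to H$ and $k_iP\to\xi$. Fix $\gamma\in\Pi$. By Lemma \ref{barrier}, $\Sigma$ contains points
$$x_i=k_ia_{H_i}u_ia_{V_i}o,\qquad u_i\in U,\quad V_i\in\p,\quad\gamma(V_i)=t\gamma(\ee)|H_i|.$$
Since $V_i\in\p$, we have $V_i/|H_i|\to t\ee$. Since $H$ is regular, $u_i'=a_{H_i}u_ia_{-H_i}$ tends to the identity. Therefore $x_i=k_iu_i'a_{H_i+V_i}o$ converges to $[\xi,H+t\ee]_\infty$, and this point belongs to $\PI\Sigma$.
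\end{proof}

\section{Final Remarks}\label{secremarks}

\subsection{Examples}

In rank two, the regular $G$-orbits in $\PI X$ form a one-parameter family of hypersurfaces. By Theorem \ref{main}, exactly one of them bounds a minimal hypersurface, namely the orbit of the centers. For the product of two hyperbolic planes with curvatures $-a_1^2$ and $-a_2^2$, this is the torus of rays whose speeds in the two factors have ratio $a_1:a_2$. For these spaces and for $SL(3,\BR)/SO(3)$, all our solutions are smooth.

In higher rank there is much more freedom. For instance, let $r=3$, and let $\sigma$ be the union of any two distinct arcs from $\ee$ to the boundary of the spherical triangle of unit vectors in $\fa^+$. Then $\{[\xi,H]_\infty:\xi\in\F,\ H\in\sigma\}$ is centered and separating. So it bounds an area minimizing hypersurface, whatever the angle between the two arcs.

\subsection{Minimal vs. Area Minimizing}

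In the product compactification of $\BH^2\times\BR$, there are curves which bound minimal surfaces but no area minimizing surface \cite{Co,KM}. Theorem \ref{main} shows that this does not happen for separating sets in the sphere at infinity of $X$.

\subsection{Remaining Questions}

Our existence proof needs $X$ to have no Euclidean factor, because (\ref{basis}) fails otherwise. It also needs codimension one, because Lemma \ref{side} is about regions rather than their boundaries. We do not treat fillings of higher codimension. Finally, the exponent $4/5$ in Theorem \ref{APP} comes from our placement of the gates. We do not know whether $\Sigma$ can always be chosen within bounded distance of $\C(\Gamma)$.

\section{Appendix}\label{secappendix}

We work in the coordinates $ua_Vo$, with the metric (\ref{horo}). For a unit vector $Y\in\fg_{-\alpha}$, viewed as a left invariant field on $N$, the field $e^{-\alpha(V)}Y$ has unit length. Such fields, together with the constant fields on $\fa$, give an orthonormal frame which is invariant under the simply transitive group $N\exp\fa$. So the Christoffel symbols of this frame are constant. The volume form is $e^{2\rho(V)}du\,dV$.

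\subsection{Proof of Lemma \ref{barrier}}

On $U_0=\{\exp Y:|Y|<1\}\subset N$, let
$$\Phi_0(\exp Y)=\frac{|Y|^2}{1-|Y|^2}.$$
Its left invariant derivatives of orders one and two are bounded by $C(1+\Phi_0)^3$. For a large number $\sigma$, define
$$U=a_{-\sigma\ee}U_0\,a_{\sigma\ee},\qquad\Phi(u)=\Phi_0(a_{\sigma\ee}ua_{-\sigma\ee}).$$
Then $a_HUa_{-H}\subset U$ for $H\in\fa^+$. Since $\alpha(\ee)\ge c$ for $\alpha>0$, the same derivatives of $\Phi$ are bounded by $Ce^{-c\sigma}(1+\Phi)^3$. Here and below, $C$ does not depend on $\sigma$. For $u\in U$, put
$$f(ua_Vo)=\varphi(V)-\Phi(u),\qquad\varphi(V)=s(V)-\kappa|z(V)|^2,$$
and let $\R=\{f\ge0\}$. This set contains $o$. It is closed in $X$ because $\Phi\to\infty$ at $\partial U$. On $\R$ we have $V\in\p$ and $\Phi\le|V|$.

We claim that $\M f>0$ on $\R$ for large $\sigma$. By (\ref{parab}), $e^{-\alpha(V)}\le Ce^{-c\Phi}$ on $\R$ for all $\alpha>0$. Computing in the invariant frame, we get
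$$|\nabla\Phi|+|\Hess\Phi|\le Ce^{-c\sigma}(1+\Phi)^3e^{-c\Phi}\le Ce^{-c\sigma}\qquad\text{on }\R.$$
The gradient $\nabla\varphi=\ee-2\kappa z$ is orthogonal to $\nabla\Phi$, so $|\nabla f|\ge|\nabla\varphi|\ge1$. By (\ref{horo}), $\Hess\varphi$ is block diagonal. On $\fa$ it is the Euclidean Hessian of $\varphi$, which is nonpositive. On the directions of $\fg_{-\alpha}$ it is $\alpha(\nabla\varphi)$ times the metric. Since $\rho(z)=0$,
$$\Delta\varphi=-2\kappa(r-1)+2\rho(\nabla\varphi)=h-2\kappa(r-1)\ge h/2.$$
The component of $\mathbf n=\nabla f/|\nabla f|$ along the $N$-orbits has length $|\nabla\Phi|/|\nabla f|$. Hence
$$\Hess\varphi(\mathbf n,\mathbf n)\le|\nabla\varphi|\,\frac{|\nabla\Phi|^2}{|\nabla f|^2}\le|\nabla\Phi|^2.$$
Altogether, $\M f\ge h/2-Ce^{-c\sigma}$ on $\R$. We fix $\sigma$ so that this is positive.

Now let $Y$ be as in the lemma, where we may take $g$ to be the identity. The set $Y\cap\R\cap\{\gamma(V)\le t\}$ is nonempty, and it is compact by (\ref{parab}). Let $p$ be a point where $f$ attains its maximum on this set. If $\gamma(V)<t$ at $p$, then $f|_Y$ has a local maximum at $p$, because the nearby points outside $\R$ have $f<0\le f(p)$. This contradicts Lemma \ref{maxp}. So $\gamma(V)=t$ at $p$. \qed

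\subsection{Proof of Lemma \ref{side}}

After applying an isometry, we may assume that $k$ is the identity and $\tau=0$. Let $w=\chi_\alpha(u)e^{\alpha(V)}$. We look for a point $p\in Z$ near $q$ with $|w(p)|\ge A$.

Let $Y\in\fg_{-\alpha}$ be the unit vector dual to $d\chi_\alpha$, and $\mathbf y=e^{-\alpha(V)}Y$. Regard $\alpha$ as a constant vector field on $\fa$. As $N$ is unimodular, $\operatorname{div}\mathbf y=0$, while $\operatorname{div}\alpha=2\langle\rho,\alpha\rangle>0$. We have
$$\nabla w=\mathbf y+w\alpha,\qquad|\nabla w|^2=1+|\alpha|^2w^2,\qquad|\Hess w|\le C(1+|w|).$$
Taking the divergence of the first identity gives $\Delta w=(|\alpha|^2+2\langle\rho,\alpha\rangle)w$. Differentiating the second along $\nabla w$ gives $\Hess w(\mathbf n,\mathbf n)=|\alpha|^2w$. Therefore
\begin{equation}\label{Mw}
\M w=2\langle\rho,\alpha\rangle\,w.
\end{equation}

First we find a point of $Z$ where $|w|$ is not small. The flow of $\mathbf y$ preserves volume, and it increases $w$ at unit rate. Let $S=B(q,1)\cap\{|w|<\epsilon_1\}$. The images of $S$ at the times $0,2\epsilon_1,4\epsilon_1,\dots$ up to $1$ are disjoint subsets of $B(q,2)$. So $\vol S\le2\epsilon_1\vol B(q,2)$, and this is less than $\theta$ for a suitable $\epsilon_1=\epsilon_1(X)>0$. By Lemma \ref{gmt}(2), there is $q'\in Z\cap B(q,1)$ with $|w(q')|\ge\epsilon_1$. Replacing $w$ by $-w$ if necessary, we assume that $w(q')\ge\epsilon_1$.

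Suppose that $w<A$ on $Z\cap\overline B(q',R)$, where $R\ge2$. Consider
$$f=w-\frac A{R^2}\,d(q',\cdot)^2.$$
We have $f(q')\ge\epsilon_1$, and $f<0$ on $Z\cap\partial B(q',R)$. So $f|_Z$ has a local maximum at a point $p\in B(q',R)$ with $\epsilon_1\le w(p)<A$. Since the curvature of $X$ is bounded and nonpositive, the gradient and the Hessian of $f-w$ are at most $CA/R$ on $B(q',R)$. Recall that $|\nabla w|\ge1$, and that $|\Hess w|\le C(1+A)$ at $p$. By (\ref{Mw}), if $R$ is large in terms of $A$ and $X$, then $\nabla f(p)\neq0$ and
$$\M f(p)\ge2\langle\rho,\alpha\rangle\epsilon_1-\frac{CA(1+A)}R>0.$$
This contradicts Lemma \ref{maxp}. The lemma follows with $L=R+1$. \qed

\end{document}
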